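\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemme}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A Sturm theorem on surfaces with density]
{A Sturm theorem for Laplace type operators on surfaces with density of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare a Laplace type operator $H$, acting on a bundle of rank $\ell$ over a compact surface of genus $\gamma$ with an arbitrary density, to the scalar Schr\"odinger operator $H_0$ associated with it by Kato's inequality. For every $\beta<2$ we prove that, if $H$ has at least $C_\beta\,\ell\,\big(k+\gamma/\log^\beta(2+\gamma/k)\big)$ eigenvalues below a number $\lambda$, then there are $k$ disjoint domains on which the ground state energy of $H_0$ is below the same number $\lambda$. The constant depends on $\beta$ only. We deduce a diamagnetic inequality for all eigenvalues and upper bounds for the spectrum of the weighted Laplacian. In the last part, we show by examples that the statement is false for $\beta>3$ and has no counterpart in higher dimensions.
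\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to obtain eigenvalue inequalities on a surface with density in which neither the metric nor the density appears. Let $(M,g)$ be a compact connected Riemannian surface of genus $\gamma$, possibly with boundary. If $M$ is not orientable, $\gamma$ is the number of cross-caps. Given a smooth density $\sigma>0$ and a smooth real potential $q$, we consider the weighted Laplacian $L_\sigma u=-\sigma^{-1}\mathrm{div}(\sigma\nabla u)$ and the operator
$$
H_0=L_\sigma+q,\qquad\text{with quadratic form}\quad Q_0(u)=\int_M\big(\abs{\nabla u}^2+qu^2\big)\,\sigma dv_g .
$$
Let $E$ be a Hermitian vector bundle of rank $\ell$ over $M$, $D$ a unitary connection on $E$, and $T$ a self-adjoint endomorphism with $T\ge q$ at every point. Real bundles are covered by complexification. These data define the Laplace type operator
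$$
H=D^*D+T,\qquad\text{with quadratic form}\quad Q(\psi)=\int_M\big(\abs{D\psi}^2+\langle T\psi,\psi\rangle\big)\,\sigma dv_g .
$$
We use Neumann conditions on $\partial M$ and list eigenvalues as $\lambda_1\le\lambda_2\le\cdots$.

\smallskip

Upper bounds for $\lambda_k(H_0)$ are usually proved by estimating the larger number
$$
\cL_k(H_0)=\inf\ \max_{1\le i\le k}\frac{Q_0(u_i)}{\int_Mu_i^2\,\sigma dv_g},
$$
where the infimum runs over nonzero Lipschitz functions $u_1,\dots,u_k$ with $u_iu_j=0$ for $i\ne j$. This is the method of Korevaar \cite{Ko} and of Grigor'yan, Netrusov and Yau \cite{GNY}. With it, Colbois, El Soufi and Savo \cite{CES} proved that, for $M$ orientable,
\begin{equation}\label{ces}
\lambda_k(L_\sigma)\le C\,\frac{\norm\sigma_\infty}{\norm\sigma_1}\,(\gamma+1)\,k .
\end{equation}
They extended \eqref{ces} to the eigenvalue gaps of Laplace type operators, and showed that a dependence on $\sigma$ is unavoidable. It is natural to ask how much is lost in passing from $\lambda_k$ to $\cL_k$ when $\sigma$ is arbitrary, and how the spectra of $H$ and $H_0$ are related.

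\smallskip

Let us review what is known about these two questions. On an interval, Sturm's oscillation theorem gives $\cL_k=\lambda_k$. In dimension two this equality requires a $k$-th eigenfunction with $k$ nodal domains \cite{HHT}, while eigenfunctions of arbitrarily high order may have only two \cite{Le}. For graphs of genus $\gamma$, Lee, Oveis Gharan and Trevisan \cite{LOT} proved that $\cL_k\le C\log^2(\gamma+2)\,\lambda_{2k}$. Because of the factor in front of the eigenvalue, an estimate of this kind does not relate the index of a Schr\"odinger operator to its number of disjoint unstable domains.

As for the second question, Kato's inequality gives $\lambda_1(H_0)\le\lambda_1(H)$ (see \cite{HSU}). Avron, Herbst and Simon \cite{AHS} showed that this diamagnetic inequality fails for higher eigenvalues. For instance, on the round sphere, the connection Laplacian of the homogeneous line bundle of degree $3$ has $\lambda_4=3/2$, whereas $\lambda_2(\Delta_g)=2$. Rozenblum \cite{Ro} and Frank \cite{Fr} proved that power-like bounds on the counting function nevertheless pass from $H_0$ to $H$.

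\smallskip

The following theorem answers both questions. The loss is entirely in the order of the eigenvalue, and it grows more slowly than the genus.

\begin{thm}\label{main}
For every $\beta\in(0,2)$ there is a constant $C_\beta$, depending only on $\beta$, with the following property. If $M$, $H_0$ and $H$ are as above, and $k$, $N$ are positive integers with
\begin{equation}\label{order}
N\ge C_\beta\,\ell\,\Big(k+\frac{\gamma}{\log^\beta(2+\gamma/k)}\Big),
\end{equation}
then
$$
\lambda_k(H_0)\le\cL_k(H_0)\le\lambda_N(H).
$$
\end{thm}

For $H=H_0$ this is a converse to Courant's nodal domain theorem, in which nodal domains are replaced by arbitrary disjoint domains. For general $H$ it is a diamagnetic inequality for the whole spectrum. In particular, for each $\epsilon>0$, an index of $H$ larger than $\epsilon\ell\gamma$ forces a number of disjoint unstable domains of $H_0$ which is proportional to $\gamma$.

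\smallskip

Consequences are collected in Section \ref{applications}. For example, applying Theorem \ref{main} to a holomorphic line bundle over a closed orientable surface, we get
$$
\lambda_k(L_\sigma)\le\frac{\norm\sigma_\infty}{\norm\sigma_1}\Big(2\pi\gamma+2\pi C_\beta\Big(k+\frac{\gamma}{\log^\beta(2+\gamma/k)}\Big)\Big).
$$
Thus \eqref{ces}, and the additive form of Korevaar's inequality due to Hassannezhad \cite{Ha}, are instances of diamagnetism. Another by-product is that the multiplicity of $\lambda_k(H_0)$ is $O(\gamma/\log^\beta\gamma)$ for fixed $k$. This may be compared with the bounds of Cheng \cite{Ch}, Besson \cite{Be} and S\'evennec \cite{Se}, the last two being linear in $\gamma$, and with the sublinear bounds proved under geometric assumptions by Letrouit and Machado \cite{LM} and by He, Wu and Zhang \cite{HWZ}.

\smallskip

In Section \ref{examples} we examine the accuracy of \eqref{order}. Coverings of a hyperbolic surface show that Theorem \ref{main} is false for $\beta>3$, already for the usual Laplacian. Hence the saving over the genus is indeed a power of the logarithm. We have not been able to decide the range $2\le\beta\le3$, and we make no attempt to compute $C_\beta$. We also show that no statement of this type holds on a closed manifold of dimension at least three.

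\smallskip

The proof occupies Sections \ref{density} to \ref{proofmain}. We first change the density so that the negative eigensections of $H$ become evenly spread. This is a version, for differential operators, of Sinkhorn's matrix scaling \cite{Si} and of Forster's isotropic position \cite{Fo}. As in \cite{LOT}, we then work in the metric induced by the eigensections. We cut the surface along level curves and shortest paths, following the separator theorems of \cite{LT,GHT}. Near a typical point, the resulting cells provide a function whose energy is negative by a definite amount, and a logarithmic cut-off localizes it. The idea that a small local gain leads to a sublinear count of eigenvalues comes from Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ}. It was brought to surfaces in \cite{LM}, through heat kernel estimates which we do not use.

Throughout, $c$ denotes a positive absolute constant which may change from line to line.

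\section{A change of density adapted to the negative eigensections}\label{density}

In this section we assume that $M$ is closed, that $T=q$ and that $\lambda_N(H)<0$. We give $\C\oplus E$ the connection $d\oplus D$, and keep the notations $D$, $H$, $Q$ for this bundle. Homomorphisms carry the Hilbert--Schmidt norm. If $U$ is a section of $\mathrm{Hom}(\C^{N+1},\C\oplus E)$ and $\Gamma\ge0$ is a Hermitian matrix of size $N+1$, we write
$$
u_\Gamma=\abs{U\Gamma^{1/2}}=(\tr U\Gamma U^*)^{1/2},\qquad X=\ell\,U^*U .
$$

\begin{lemme}\label{gauge}
There exist a smooth function $\rho>0$, smooth positive measures $\tau,\nu,m$ on $M$, a smooth section $U$ with $\abs U=1$, and a diagonal matrix $\Theta$ with entries in $(0,1]$, with the following properties.

\smallskip\noindent (i) For every Lipschitz function $f$ one has $Q_0(\rho f)=\ell\,\cQ(f)$, where
$$
\cQ(f)=\cE(f)-\int_Mf^2d\nu,\qquad\cE(f)=\int_M\abs{\nabla f}^2d\tau .
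$$

\noindent (ii) $\abs{DU}^2d\tau<d\nu$ at every point, and $W:=\nu(M)\ge N/(2\ell)$.

\smallskip\noindent (iii) $\int_MX\,d\nu\le2I$ and $\int_MX\,dm\le I$.

\smallskip\noindent (iv) For every $\Gamma\ge0$ and every Lipschitz function $\zeta\ge0$,
$$
\cQ(\zeta u_\Gamma)\le\int_Mu_\Gamma^2\abs{\nabla\zeta}^2d\tau-\frac12\int_M\zeta^2\tr\big(U(\Theta\Gamma+\Gamma\Theta)U^*\big)\,dm .
$$
\end{lemme}

\begin{proof}
For a smooth function $p>0$, let $-\theta_1(p)\le\dots\le-\theta_N(p)$ be the first $N$ eigenvalues of the problem $H\psi=\lambda p\psi$ on $E$. Let $-\theta_0(p)$ be the first eigenvalue of $H_0u=\lambda pu$. By our assumption and Kato's inequality, $0<\theta_i(p)\le\theta_0(p)$. Therefore the product
$$
G(p)=\theta_1(p)\cdots\theta_N(p)
$$
is at most $1$ on the set of weights with $\theta_0(p)=1$. Fix a weight $p$ in this set for which $G(p)$ is at least $e^{-1/10}$ times the supremum.

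Let $\psi_1,\dots,\psi_N$ be corresponding eigensections, orthonormal in $L^2(p\sigma dv_g)$. Let $\psi_0>0$ be the scalar ground state, with squared norm $1/10$, regarded as a section of the summand $\C$. Put
$$
\Psi=(\psi_0,\dots,\psi_N),\quad\rho=\abs\Psi,\quad U=\Psi/\rho,\quad\Theta=\mathrm{diag}(\theta_0(p),\dots,\theta_N(p)).
$$
Then $H\Psi=-p\Psi\Theta$. Taking the real inner product with $U$ and using $\abs U=1$, we find
\begin{equation}\label{newweight}
H_0\rho=-p'\rho,\qquad\text{where}\quad p'=\abs{DU}^2+p\,\langle U\Theta,U\rangle>\abs{DU}^2 .
\end{equation}
As $\rho$ is positive, $\theta_0(p')=1$. Hence $G(p')\le e^{1/10}G(p)$.

Let $b_1,\dots,b_N$ be the eigenvalues of the Gram matrix of $\psi_1,\dots,\psi_N$ in $L^2(p'\sigma dv_g)$, and let $b_0$ be the squared norm of $\psi_0$ in that space. The min-max principle, applied to the span of $\psi_1,\dots,\psi_N$, gives $G(p')\ge G(p)/(b_1\cdots b_N)$. So $\sum_{i\ge1}\log b_i\ge-1/10$. On the other hand, since $\theta_0(p)=1$,
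$$
\sum_{i\ge0}b_i=\int_M\rho^2p'\sigma dv_g=-Q_0(\rho)\le\int_M\rho^2p\,\sigma dv_g=N+\frac1{10}.
$$
It follows that
$$
b_0+\sum_{i\ge1}(b_i-1-\log b_i)\le\frac15 .
$$
All the terms are nonnegative and $1-\log2>1/5$, so every $b_i$ is at most $2$. Moreover $\sum_{i\ge1}b_i\ge N+\sum_{i\ge1}\log b_i\ge N/2$.

We now set $d\tau=\ell^{-1}\rho^2\sigma dv_g$, $d\nu=p'd\tau$ and $dm=p\,d\tau$. Property (i) follows from \eqref{newweight} by an integration by parts. The matrices in (iii) are the Gram matrices of $\psi_0,\dots,\psi_N$ for the weights $p'$ and $p$, and $\psi_0$ is pointwise orthogonal to the other $\psi_i$. This gives (ii) and (iii). Finally, for $V=\Psi\Gamma^{1/2}$, Kato's inequality and an integration by parts give
$$
Q_0(\zeta\abs V)\le Q(\zeta V)=\int_M\big(\abs V^2\abs{\nabla\zeta}^2+\zeta^2\,\mathrm{Re}\langle HV,V\rangle\big)\sigma dv_g,
$$
which is (iv).
\end{proof}

By (ii), for $\kappa>0$ small the Riemannian metric $h=\mathrm{Re}\langle DU,DU\rangle+\kappa g$ satisfies $(\tr_gh)\,d\tau\le d\nu$. We fix such a metric. The distance $d$, the open balls $B(x,r)$ and the Lipschitz constants below all refer to $h$. For every Lipschitz function $f$,
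\begin{equation}\label{gradient}
\abs{\nabla f}^2d\tau\le\abs{df}_h^2\,d\nu .
\end{equation}
If $0\le\Gamma\le I$, then $u_\Gamma$ takes its values in $[0,1]$ and is $1$-Lipschitz.

Let $\Pi_x$ be the orthogonal projection onto $(\ker U(x))^\perp$. Its rank is at most $\ell+1\le2\ell$, and $u_{\Pi_x}(x)=1$. Hence $u_{\Pi_x}\ge1/2$ on $B(x,1/2)$, while $\int u_{\Pi_x}^2d\nu\le4$ by (iii). Therefore
\begin{equation}\label{ball}
\nu\big(B(x,1/2)\big)\le16\qquad\text{for all }x\in M .
\end{equation}

The last term in (iv) has no sign in general. The next lemma enlarges a given matrix so that this term becomes harmless.

\begin{lemme}\label{majorant}
Let $\Lambda\ge2$. There is a linear order-preserving map $\Phi$ on Hermitian matrices such that $\Phi(I)\le(c\log\Lambda)I$ and, for all $\Sigma\ge0$,
$$
\Phi(\Sigma)\ge\Sigma,\qquad\tr\Phi(\Sigma)\le(c\log\Lambda)\tr\Sigma .
$$
Moreover, if $\Gamma=\Phi(\Sigma)(I+\Phi(\Sigma))^{-1}$ and $L\ge1$, there is a Lipschitz function $v$ with $0\le v\le u_\Gamma$, equal to $u_\Gamma$ on $\{u_\Gamma\ge1/2\}$ and to $0$ on $\{u_\Gamma\le e^{-L}/2\}$, such that
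$$
\cQ(v)\le\Big(\frac3{L^2}+\frac1{\Lambda^2}\Big)\frac{\tr\Gamma}\ell .
$$
\end{lemme}

\begin{proof}
Let $s_0,\dots,s_N$ be the entries of $\Theta'=\Theta+\Lambda^{-2}I$. They lie in $J\le c\log\Lambda$ dyadic intervals $(a,2a]$. If $s_i$ and $s_j$ lie in the same interval $(a,2a]$, we set
$$
Z_{ij}=J\,\frac{a^2+s_is_j}{a(s_i+s_j)}=J+J\,\frac{(s_i-a)(s_j-a)}{a(s_i+s_j)},
$$
and otherwise we set $Z_{ij}=0$. The Cauchy matrix $\big(1/(s_i+s_j)\big)$ is nonnegative. By the second expression and the Cauchy--Schwarz inequality, $Z$ therefore dominates the matrix whose entries all equal $1$. By the first expression, the matrix $\big((s_i+s_j)Z_{ij}\big)$ is nonnegative. Also $Z_{ii}\le2J$.

Define $\Phi(\Sigma)=(Z_{ij}\Sigma_{ij})$. The Schur product theorem gives the first assertions. It also shows that $S=\Phi(\Sigma)$ satisfies $\Theta'S+S\Theta'\ge0$. Consequently
$$
(I+S)(\Theta'\Gamma+\Gamma\Theta')(I+S)=\Theta'S+S\Theta'+2S\Theta'S\ge0,
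$$
that is, $\Theta\Gamma+\Gamma\Theta\ge-2\Lambda^{-2}\Gamma$. Write $u=u_\Gamma$. From (iii) and (iv) we get
$$
\cQ(\zeta u)\le\int_Mu^2\abs{\nabla\zeta}^2d\tau+\frac{\tr\Gamma}{\Lambda^2\ell},\qquad\int_Mu^2d\nu\le\frac{2\tr\Gamma}\ell .
$$
With $\zeta=1$ this gives $\cE(u)\le3\tr\Gamma/\ell$. Now let $\zeta$ be the function $1+L^{-1}\log(2u)$, truncated to $[0,1]$. Then $u\abs{\nabla\zeta}\le\abs{\nabla u}/L$, and $v=\zeta u$ has the required properties.
\end{proof}

\section{Decomposition of a surface into cells}\label{decomposition}

The following lemma is the only place where the topology of $M$ is used.

\begin{lemme}\label{cells}
Let $(M,h)$ be a closed connected Riemannian surface of genus $\gamma$, and let $\nu$ be a smooth measure of total mass $W$. Let $0<\delta\le W$ and $R\ge100$. There exist a $(c/R)$-Lipschitz function $\eta_0:M\to[0,1]$ and a covering of $M$ by at most $c(\gamma+W/\delta)$ compact sets, called cells, with disjoint interiors and boundaries of measure zero, such that:

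\smallskip\noindent a) the set $G_0$ of points $x$ with $\eta_0=1$ on $B(x,1)$ satisfies $\nu(G_0)\ge W/2$;

\smallskip\noindent b) every cell $F$ satisfies $\nu(F)\le\delta$, and $\partial F\cap\{\eta_0>0\}$ is contained in a union $Y_F$ of at most nine curves, each of length at most $2R$.
\end{lemme}

\begin{proof}
\emph{Step 1: layers.} Take a fine triangulation of $M$ and a polyhedral metric $d'$, Euclidean on each triangle and $2$-bi-Lipschitz to $h$. We require every triangle to have diameter at most $1$ and measure at most $\delta$. In this proof, lengths refer to $d'$.

Fix a vertex $o$ and draw a shortest path from $o$ to each vertex. These paths cut the triangles into convex polygons, each of which we triangulate from an interior point. For a vertex $x$ of the new triangulation, let $r(x)$ be the least length of an edge path from $o$ to $x$. Every new vertex is joined to an old one by an edge path of length at most $3$. So, if we extend $r$ linearly to the triangles, then $\abs{r-d'(o,\cdot)}\le5$ on $M$.

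For $s\in(0,R)$ put $\varrho=\mathrm{dist}\big(d'(o,\cdot),s+R\mathbb Z\big)$. The average over $s$ of $\nu\{\varrho\ge R/5\}$ is $3W/5$. We may thus choose $s$ so that this measure is at least $W/2$ and no vertex has $r\in s+R\mathbb Z$. Let $\eta_0$ be the function $20\varrho/R-1$, truncated to $[0,1]$. It satisfies a), and it vanishes on the set $\{r\in s+R\mathbb Z\}$.

This set is a disjoint union of $e\ge0$ circles. They cut $M$ into $p$ connected subsurfaces $P$, with $p\le e+1$. Each circle is a lower boundary circle of one of these subsurfaces and an upper boundary circle of another.

\smallskip
\emph{Step 2: a forest and its dual graph.} Let $\hat P$ be the closed surface obtained by collapsing each boundary circle of $P$ to a point. A triangle meets at most one of the levels. Hence the triangulation induces a cell structure on $\hat P$ whose faces have at most three sides.

For each vertex $x\ne o$ of the triangulation lying in $P$, we select the first edge of a shortest edge path from $x$ to $o$, or the part of this edge which lies in $P$. For each collapsed upper circle, we select one edge ending at it. The selected edges form a spanning forest of $\hat P$. Each of its trees has exactly one root, which is either $o$ or a collapsed lower circle, and the path from any vertex to its root has length at most $R$. Let $l_P$ be the number of roots.

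Consider the graph whose nodes are the faces of $\hat P$ and whose links are dual to the edges outside the forest. It is connected, since a forest does not separate $\hat P$, and its degrees are at most $3$. By Euler's formula its first Betti number is $c_P=l_P+1-\chi(\hat P)$. As $\sum l_P=e+1$ and $\sum\chi(\hat P)=\chi(M)+2e$, we have
\begin{equation}\label{betti}
\sum_Pc_P=(p-1-e)+2-\chi(M)\le2\gamma .
\end{equation}

\emph{Step 3: the cells.} Delete $c_P$ links so as to obtain a tree $\mathcal T$, root this tree, and mark the ends of the deleted links. Next, as long as this is possible, mark a lowest node whose subtree has measure greater than $\delta$, and disregard that subtree from then on. This marks at most $\nu(P)/\delta$ further nodes. Finally, add the lowest common ancestors of all pairs of marked nodes. We obtain a set $S$ with $\abs S\le2(2c_P+\nu(P)/\delta)$, such that each component of $\mathcal T\setminus S$ has measure at most $\delta$ and is adjacent to at most two nodes of $S$.

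Suppose that $S\ne\emptyset$. We take as cells the faces in $S$ and the unions of the faces in each component of $\mathcal T\setminus S$. There are at most $4\abs S$ of them. The boundary of such a cell $F$ is a cycle mod $2$ in $\hat P$, and at most three of its edges lie outside the forest. Add to this cycle these edges and the paths from their ends to the roots. The result is a chain in the forest whose boundary consists of roots, so it is zero. This proves b) for $F$.

If $S=\emptyset$, then $\nu(P)\le\delta$, and $\eta_0$ vanishes on $\partial P$. We gather all such subsurfaces into at most $1+2W/\delta$ cells of measure at most $\delta$, for which $Y_F=\emptyset$. The bound on the number of cells now follows from \eqref{betti}.
\end{proof}

\section{Disjointly supported functions of negative energy and proof of Theorem \ref{main}}\label{proofmain}

We return to the situation of Section \ref{density}. Theorem \ref{main} will be deduced from the following statement.

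\begin{thm}\label{many}
For every $\alpha\in(0,1/100]$ there is a number $\Lambda_0$, depending only on $\alpha$, with the following property. Assume that $\Lambda\ge\Lambda_0$ and that the integer $k$ satisfies
$$
\gamma\le\Lambda W,\qquad1\le k\le W\exp\big(-\Lambda^{\frac12+18\alpha}\big).
$$
Then there are Lipschitz functions $g_1,\dots,g_k$ with $\cQ(g_i)<0$ and $g_ig_j=0$ for $i\ne j$.
\end{thm}

In the proof we use the parameters
$$
K=\Lambda^\alpha,\qquad R=K^8,\qquad t=K^{-4},\qquad\varepsilon=t/10,\qquad L=K^{17}\Lambda^{1/2}.
$$
All the inequalities below are asserted for $\Lambda$ large in terms of $\alpha$. Note that $K^{100}\le\Lambda$ and $W\ge1$. We apply Lemma \ref{cells} with $\delta=1/\Lambda$ and obtain at most $c\Lambda W$ cells.

\subsection{Hubs and weights}

For each cell $F$, we cover $Y_F$ by at most $cK^{12}$ balls of radius $\varepsilon$, and we call their centers the \emph{hubs} of $F$. Hubs of different cells are counted separately, so their total number is at most $cK^{12}\Lambda W$. A hub $b$ is said to be
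\begin{itemize}
\item \emph{light} if $\nu(B(b,2\varepsilon))<\Lambda^{-2}$,
\item \emph{crowded} if $B(b,1/8)$ contains more than $\Lambda^2$ hubs,
\item \emph{good} if it is neither light nor crowded.
\end{itemize}
Observe that a point of $M$ belongs to $B(b,2\varepsilon)$ for at most $\Lambda^2$ good hubs $b$.

The other hubs can be removed at a negligible cost. To each light hub $b$ we associate the radial cut-off which is $0$ on $B(b,\varepsilon)$, is $1$ outside $B(b,2\varepsilon)$, and has slope $1/\varepsilon$ in between. A maximal $\frac14$-separated set of crowded hubs has at most $cK^{12}W/\Lambda$ elements. To each of them we associate the similar cut-off with radii $3/8$ and $1/2$.

Let $\eta_1$ be the minimum of $1$ and all these functions. It vanishes on $B(b,\varepsilon)$ for every hub $b$ which is not good. By \eqref{ball},
$$
\int_M\big(\mathbf 1_{\{\eta_1<1\}}+\abs{d\eta_1}_h^2\big)\,d\nu\le\frac{cK^{20}W}\Lambda\le\frac W{R^2}.
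$$
We define the \emph{weight} of a cell by
$$
\omega(F)=\frac1\Lambda+R^2\int_F\big(\mathbf 1_{\{\eta_1<1\}}+\abs{d\eta_1}_h^2\big)\,d\nu,
$$
and the weight of a family of cells as the sum of their weights. The weight of all the cells together is at most $cW$. Put $\eta=\eta_0\eta_1$. If $\cF$ is a family of cells with union $\Omega$, then, by \eqref{gradient},
\begin{equation}\label{weights}
\nu(\Omega)\le\frac{\abs\cF}\Lambda\le\omega(\cF),\qquad
\nu(\Omega\cap\{\eta_1<1\})+\int_\Omega\abs{\nabla\eta}^2d\tau\le\frac{c\,\omega(\cF)}{R^2}.
\end{equation}

\subsection{The cells around a typical point}

\begin{lemme}\label{sites}
There is a set $G\subset M$ with $\nu(G)\ge W/4$ having the following property. To each $x\in G$ one can associate a nonempty family of cells $\cF_x$ with union $\Omega$, a set $A\subset\Omega$, and a Lipschitz function $\phi:M\to[0,1]$ vanishing outside the interior of $\Omega$, such that $\phi=\eta_0=1$ on $A$ and
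\begin{equation}\label{site}
\nu(A)\le16,\qquad\cE(\phi)\le K^3\nu(A),\qquad\omega(\cF_x)\le RK^3\nu(A).
\end{equation}
Moreover, each $F\in\cF_x$ either contains $x$ or satisfies $d(x,Y_F)<1/4$.
\end{lemme}

\begin{proof}
For a cell $F$, let $A_F$ be the set of points $x\in G_0$ with $d(x,M\setminus F)\ge1/K$.

\smallskip\noindent
\emph{First case: $x$ belongs to some $A_F$.} We discard the sets $A_F$ for which $\omega(F)>K\nu(A_F)$. Their total measure is at most $cW/K$. For the others we take $\cF_x=\{F\}$, $A=A_F$ and $\phi=\min\{1,K\,d(\cdot,M\setminus F)\}$. Then $\cE(\phi)\le K^2\nu(F)\le K^2\omega(F)$, and \eqref{site} holds.

\smallskip\noindent
\emph{Second case: $x\in G_0$ belongs to no $A_F$.} For each cell $F$, choose at most $cRK$ points such that the balls of radius $1/K$ around them cover $Y_F$, and give each of these points the mass $\omega(F)$. This defines a measure $\mu$ with $\mu(M)\le cRKW$.

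For $1/K\le r\le1/12$, let $\cF(x,r)$ be the family of cells which meet $B(x,2r)$. This ball is connected, it is contained in no cell, and $\eta_0=1$ on it. Hence it meets $Y_F$ for every $F\in\cF(x,r)$, and
\begin{equation}\label{count}
\Lambda^{-1}\le\omega(\cF(x,r))\le\mu(B(x,3r)).
\end{equation}
If $y\in B(z,3r)$, then $B(y,3r)\subset B(z,6r)$. So Fubini's theorem gives
$$
\int_M\frac{\mu(B(z,3r))}{\nu(B(z,6r))}\,d\nu(z)\le\mu(M).
$$
Let $r_j=6^j/K$, and let $J$ be the largest integer with $r_J\le1/12$. After discarding a set of measure at most $cW\log K/K$, we may assume that
\begin{equation}\label{transport}
\mu(B(x,3r_j))\le RK^2\,\nu(B(x,r_{j+1}))\qquad\text{for }0\le j\le J .
\end{equation}
By \eqref{count} and \eqref{transport}, $\nu(B(x,r_1))\ge\Lambda^{-2}$. By \eqref{ball}, $\nu(B(x,r_{J+1}))\le16$. Since $J\to\infty$ as $\Lambda\to\infty$, we have $K^J>16\Lambda^2$. Hence there is a least $j\in\{1,\dots,J\}$ with
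$$
\nu(B(x,r_{j+1}))\le K\,\nu(B(x,r_j)).
$$
We take $\cF_x=\cF(x,r_j)$ and $A=B(x,r_j)$. For $\phi$ we take the radial function of slope $1/r_j\le K$ which equals $1$ on $A$ and $0$ outside $B(x,2r_j)$. Then \eqref{site} follows from \eqref{gradient}, \eqref{count} and \eqref{transport}.

\smallskip
The set $G$ is what remains of $G_0$.
\end{proof}

\subsection{A localized function of negative energy}

We denote by $\mathbb P$ and $\mathbb E$ the probability and the expectation for $x$ chosen in $G$ according to $\nu/\nu(G)$. All the objects constructed here depend measurably on $x$.

\begin{lemme}\label{local}
For each $x\in G$ there is a Lipschitz function $f_x\ge0$ with
$$
\cQ(f_x)\le-\Lambda^{-2},\qquad\cE(f_x)\le\int_Mf_x^2\,d\nu\le\Lambda^2 .
$$
Moreover, for almost every $z\in M$, one has $\mathbb P\big(f_x(z)>0\big)\le\Lambda^5e^{2L}/W$.
\end{lemme}

\begin{proof}
For a good hub $b$, let $X_b$ be the $\nu$-average of $X$ over $B(b,2\varepsilon)$. Its trace is $\ell$. Fix $x\in G$, with $\Omega$, $A$, $\phi$ as in Lemma \ref{sites}, and put
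$$
\Sigma=K^5\sum X_b,
$$
where the sum runs over the good hubs of the cells of $\cF_x$. Let $\Gamma$, $u=u_\Gamma$ and $v$ be given by Lemma \ref{majorant}. By \eqref{weights} and \eqref{site},
$$
\frac{\tr\Gamma}\ell\le c\,(\log\Lambda)K^{17}\abs{\cF_x}\le K^{29}\Lambda\,\nu(A).
$$
Since $L^2=K^{34}\Lambda$, we get
\begin{equation}\label{energyv}
\cQ(v)\le4K^{-5}\nu(A).
\end{equation}

We claim that, for every hub $b$ occurring in $\Sigma$,
\begin{equation}\label{high}
v\ge1-t/2\qquad\text{on }B(b,\varepsilon).
\end{equation}
Indeed, $1-u^2=\tr U(I-\Gamma)U^*$ and $I-\Gamma\le(I+K^5X_b)^{-1}$. The average of $1-u^2$ over $B(b,2\varepsilon)$ is therefore at most
$$
\frac1\ell\sum_i\frac{\xi_i}{1+K^5\xi_i},
$$
where $\xi_1\ge\xi_2\ge\cdots$ are the eigenvalues of $X_b$. Each of the first $2\ell$ terms of the sum is at most $K^{-5}$. The function $u_{I-\Pi_b}$ is $1$-Lipschitz and vanishes at $b$, so that
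$$
\sum_{i>2\ell}\xi_i\le\tr\big((I-\Pi_b)X_b\big)\le4\varepsilon^2\ell .
$$
Thus the average is at most $3K^{-5}$, and $u\ge1-3K^{-5}$ at some point of $B(b,2\varepsilon)$. As $u$ is $1$-Lipschitz, $u\ge1-3K^{-5}-3\varepsilon\ge1-t/2$ on $B(b,\varepsilon)$. There $v=u$, which proves \eqref{high}.

We now lower the energy of $v$ by raising it inside $\Omega$. Let
$$
w=\eta\cdot(1-t/2+t\phi).
$$
Then $w\le v$ on $\partial\Omega$. To see this, let $y\in\partial\Omega$ with $\eta(y)>0$. Since $\eta_0(y)>0$, the point $y$ lies in $Y_F$ for some $F\in\cF_x$, hence in $B(b,\varepsilon)$ for some hub $b$ of $F$. This hub is good because $\eta_1(y)>0$. As $\phi(y)=0$, \eqref{high} gives $w(y)\le v(y)$.

The function $f_x$ equal to $\max\{v,w\}$ on $\Omega$ and to $v$ elsewhere is thus Lipschitz, and
$$
\cQ(f_x)\le\cQ(v)+\int_\Omega\abs{\nabla w}^2d\tau-\int_\Omega(w^2-v^2)_+\,d\nu .
$$
By \eqref{weights} and \eqref{site},
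$$
\int_\Omega\abs{\nabla w}^2d\tau\le2t^2\cE(\phi)+\frac{c\,\omega(\cF_x)}{R^2}\le cK^{-5}\nu(A).
$$
For the same reasons, the set $A\cap\{\eta_1=1\}$ has measure at least $\nu(A)/2$. On this set $w=1+t/2$ and $v\le1$, so that $w^2-v^2\ge t=K^{-4}$. Using \eqref{energyv} and $\nu(A)\ge(RK^3\Lambda)^{-1}$, we obtain
$$
\cQ(f_x)\le\Big(cK^{-5}-\frac12K^{-4}\Big)\nu(A)\le-\Lambda^{-2}.
$$
In particular $\cE(f_x)\le\int f_x^2d\nu\le2\tr\Gamma/\ell+4\nu(\Omega)\le\Lambda^2$.

It remains to estimate the probability. The $\frac14$-neighborhood of $Y_F$ is covered by $cR$ balls of radius $1/2$. By \eqref{ball} and the last assertion of Lemma \ref{sites}, we have $\mathbb P(F\in\cF_x)\le cR/W$ for every cell $F$. Hence $\mathbb P(z\in\Omega)\le cR/W$ for almost every $z$. Since good hubs are neither light nor crowded,
$$
\sum_{b\text{ good}}X_b\le\Lambda^4\int_MX\,d\nu\le2\Lambda^4I .
$$
Therefore
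$$
\mathbb E\,\Gamma\le\Phi(\mathbb E\,\Sigma)\le\frac{cK^{13}\Lambda^4\log\Lambda}W\,I .
$$
As $\abs{U(z)}=1$, the same number bounds $\mathbb E\,u(z)^2$. If $f_x(z)>0$, then $z\in\Omega$ or $u(z)>e^{-L}/2$. We conclude by Markov's inequality.
\end{proof}

\subsection{Proofs of Theorems \ref{many} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{many}]
Choose $2k$ independent random points $x_1,\dots,x_{2k}$ in $G$. Write $f_i=f_{x_i}$ and
$$
I_i=\sum_{j\ne i}\int_{\{f_i>0\}}\big(\abs{\nabla f_j}^2d\tau+f_j^2\,d\nu\big).
$$
The assumption on $k$ reads $k\le We^{-KL}$. By independence and Lemma \ref{local},
$$
\mathbb E\,I_i\le\frac{4k\Lambda^7e^{2L}}W\le\frac12\Lambda^{-8}.
$$
So the points can be chosen in such a way that $\sum I_i\le k\Lambda^{-8}$. Then $I_i\le\Lambda^{-8}$ for at least $k$ indices $i$.

Let $\bar f_i=\max_{j\ne i}f_j$ and $g_i=(f_i-\bar f_i)_+$. Clearly $g_ig_j=0$ for $i\ne j$. We have $\cE(g_i)^{1/2}\le\cE(f_i)^{1/2}+I_i^{1/2}$ and $g_i^2\ge f_i^2-2f_i\bar f_i$. For the indices with $I_i\le\Lambda^{-8}$, it follows that
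$$
\cQ(g_i)\le\cQ(f_i)+4\Lambda I_i^{1/2}+I_i\le-\Lambda^{-2}+5\Lambda^{-3}<0 .
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first inequality is the min-max principle. For the second, we may replace $T$ by $q$, since this does not increase $\lambda_N(H)$, and we may add a constant to $q$. It is then enough to assume that $\lambda_N(H)<0$ and to find $k$ Lipschitz functions with $Q_0(u_i)<0$ and $u_iu_j=0$ for $i\ne j$.

Suppose first that $M$ is closed. Choose $\alpha\in(0,1/100]$ with $\beta(\frac12+18\alpha)<1$, and set
$$
y=\gamma/k,\qquad\Lambda=\max\{\Lambda_0,\log^\beta(2+y)\}.
$$
As $y\to\infty$, the quantity $\exp(\Lambda^{1/2+18\alpha})$ grows more slowly than any positive power of $y$. We can therefore fix $C_\beta\ge2$ such that, for all $y\ge0$,
$$
\exp\big(\Lambda^{\frac12+18\alpha}\big)\le\frac{C_\beta}2\Big(1+\frac y{\log^\beta(2+y)}\Big).
$$
Since $W\ge N/(2\ell)$, condition \eqref{order} implies both assumptions of Theorem \ref{many}. By Lemma \ref{gauge} (i), the functions $u_i=\rho g_i$ are as required.

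Suppose now that $\partial M\ne\emptyset$. Fix an $N$-dimensional space of smooth sections on which $Q$ is negative definite. Attach a disk to each boundary circle. The bundle $E$ is trivial, so the metrics, the connection and these sections extend smoothly to the closed surface, which has genus $\gamma$. Choose on it a smooth potential $\hat q$, with $\abs{\hat q}\le\max\abs q$, such that $\hat q\ge0$ on the disks and $\hat q\ge q$ on $M$, with equality outside a thin collar of $\partial M$. Extend $\sigma$ to a smooth positive density whose integral over the disks is small. If the collar and this integral are small enough, the extended form is still negative definite on our space. The closed case provides $k$ functions of negative energy, and their restrictions to $M$ satisfy $Q_0<0$.
\end{proof}

\section{Eigenvalues of magnetic and weighted Laplacians}\label{applications}

In this section we fix $\beta\in(0,2)$ and write
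$$
n(k,\gamma)=C_\beta\Big(k+\frac\gamma{\log^\beta(2+\gamma/k)}\Big).
$$
We start with open surfaces, a setting which includes Dirichlet boundary conditions.

\begin{cor}\label{open}
Let $M$ be a connected surface without boundary, not necessarily compact or complete, of finite genus $\gamma$. Assume that $Q$ is negative definite on a space of smooth compactly supported sections of dimension at least $\ell\,n(k,\gamma)$. Then there are $k$ compactly supported Lipschitz functions with $Q_0(u_i)<0$ and $u_iu_j=0$ for $i\ne j$.
\end{cor}

\begin{proof}
We may assume that the space is finite-dimensional. Let $\xi:M\to[0,1]$ be a smooth compactly supported function, equal to $1$ near the supports of these sections. Let $M'$ be a compact connected subsurface of genus $\gamma$ whose interior contains the support of $\xi$. The potential $q'=\xi^2q+\xi L_\sigma\xi$ agrees with $q$ near the supports of the sections, and
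$$
Q_0(\xi u)=\int_{M'}\big(\xi^2\abs{\nabla u}^2+q'u^2\big)\sigma dv_g\le\int_{M'}\big(\abs{\nabla u}^2+q'u^2\big)\sigma dv_g .
$$
Apply Theorem \ref{main} on $M'$ with $T=q'$, and multiply the resulting functions by $\xi$.
\end{proof}

In particular, if $H_0$ has finite index $k-1$, then the index of $H$ is less than $\ell\,n(k,\gamma)$. So every estimate for the number of bound states of $H_0$, whatever its form, gives an estimate for $H$ which is uniform in the connection.

The functions on a covering of degree $d$ are the sections of a flat bundle of rank $d$. Theorem \ref{main} therefore gives the following.

\begin{cor}
Let $\tilde M$ be a Riemannian covering of degree $d$ of a compact surface $M$ of genus $\gamma$, and let $\tilde H_0$ be the lift of $H_0$. Then $\lambda_N(\tilde H_0)\ge\cL_k(H_0)$ whenever $N\ge d\,n(k,\gamma)$.
\end{cor}

Next we prove the upper bound announced in the introduction.

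\begin{cor}
On a closed orientable surface of genus $\gamma$, for every density $\sigma$ and every $k\ge1$,
$$
\lambda_k(L_\sigma)\le\cL_k(L_\sigma)\le2\pi\,\frac{\norm\sigma_\infty}{\norm\sigma_1}\,\big(\gamma+n(k,\gamma)\big).
$$
\end{cor}

\begin{proof}
Let $N=\lceil n(k,\gamma)\rceil$, $d=N+\gamma-1$ and $V=2\pi d\,\sigma/\norm\sigma_1$. A holomorphic line bundle of degree $d$ carries a Hermitian metric with curvature $V\,dv_g$. Its holomorphic sections satisfy $D^*D\psi=V\psi$, where the adjoint is taken for the density $1$. By the Riemann--Roch theorem they form a space of dimension at least $N$. Hence $\lambda_N(D^*D-V)\le0$, and Theorem \ref{main} gives $\cL_k(\Delta_g-V)\le0$. The result follows because $\int\abs{\nabla u}^2\sigma dv_g\le\norm\sigma_\infty\int\abs{\nabla u}^2dv_g$.
\end{proof}

The last consequence rests on the following form of Courant's argument, which holds on a compact connected manifold of any dimension.

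\begin{lemme}\label{courant}
For every $k\ge1$, one has $\cL_{k+1}(H_0)>\lambda_k(H_0)$.
\end{lemme}

\begin{proof}
Suppose not. Passing to the weak limit in a normalized minimizing sequence, we find nonzero functions $u_1,\dots,u_{k+1}\in H^1(M)$, with $u_iu_j=0$ for $i\ne j$, whose Rayleigh quotients are at most $\lambda_k$. Some nonzero combination of $u_1,\dots,u_k$ is orthogonal to the first $k-1$ eigenfunctions, and is then an eigenfunction. It vanishes on the set $\{u_{k+1}\ne0\}$, which has positive measure. This is impossible.
\end{proof}

\begin{cor}
On a compact surface of genus $\gamma$, the multiplicity of $\lambda_k(H_0)$ is less than $n(k+1,\gamma)$.
\end{cor}

Indeed, for $N\ge n(k+1,\gamma)$ we have $\lambda_N(H_0)\ge\cL_{k+1}(H_0)>\lambda_k(H_0)$.

\section{Examples on hyperbolic surfaces and in higher dimensions}\label{examples}

Here we show that the power of the logarithm in Theorem \ref{main} cannot exceed $3$, and that the restriction to surfaces is necessary. In both examples $\sigma=1$ and $q=0$.

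\subsection{Hyperbolic surfaces}

\begin{prop}
Let $\beta>3$ and $C>0$. There exist a closed hyperbolic surface, of some genus $\gamma$, and positive integers $k$, $N$ such that
$$
N\ge C\Big(k+\frac\gamma{\log^\beta(2+\gamma/k)}\Big)\qquad\text{and}\qquad\lambda_N(\Delta_g)<\cL_k(\Delta_g).
$$
\end{prop}

\begin{proof}
Let $M_j$ be a tower of finite regular coverings of a closed orientable hyperbolic surface, with injectivity radius tending to infinity. Denote their genus by $\gamma_j$, so that $\abs{M_j}=4\pi(\gamma_j-1)$. Fix a large number $R$, and let $a$ be the area of a hyperbolic disk $B_R$ of radius $R$.

For $j$ large, every smooth domain $V\subset M_j$ with $\abs V\le a$ satisfies
\begin{equation}\label{isop}
\abs{\partial V}\ge\sqrt{4\pi\abs V+\abs V^2}.
\end{equation}
Indeed, the right-hand side is subadditive, so we may assume that $V$ is connected. We may also assume that $\abs{\partial V}\le\sqrt{4\pi a+a^2}$. Then each boundary curve bounds a disk, whose area is at most the length of the curve. The domain $V$ cannot be the complement of these disks, because $\abs{M_j}\to\infty$. Hence it lies in one of them and lifts to the hyperbolic plane, where \eqref{isop} is the isoperimetric inequality.

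By \eqref{isop} and symmetrization, an open set of area at most $a$ has first Dirichlet eigenvalue at least that of $B_R$. The disk $B_R$ lies in a strip $\{\abs s<R\}$, where $s$ is a Busemann function. In this strip $e^{s/2}\cos(\pi s/2R)$ is, for the proper sign of $s$, a positive eigenfunction with eigenvalue $\frac14+\frac{\pi^2}{4R^2}$. Among $k_j=\lceil\abs{M_j}/a\rceil$ disjoint open sets, one has area at most $a$. Therefore, on $M_j$,
$$
\cL_{k_j}(\Delta_g)\ge\frac14+\frac{\pi^2}{4R^2}.
$$

Let $N_j$ be the number of eigenvalues of $M_j$ below $\frac14+\frac1{R^2}$, so that $\lambda_{N_j}<\cL_{k_j}$. The limit multiplicity formula \cite{DW} gives
$$
\lim_{j\to\infty}\frac{N_j}{\abs{M_j}}=\frac1{2\pi}\int_0^{1/R}s\tanh(\pi s)\,ds\ge\frac c{R^3}.
$$
On the other hand $\gamma_j/k_j\to a/4\pi$, and $a$ is comparable to $e^R$. For $j$ large, the ratio of $N_j$ to $k_j+\gamma_j/\log^\beta(2+\gamma_j/k_j)$ is thus at least a constant, depending only on $\beta$, times $R^{\beta-3}$. It suffices to take $R$ large.
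\end{proof}

\subsection{Manifolds of dimension at least three}

\begin{prop}
Let $M$ be a closed connected manifold of dimension at least $3$, and let $N\ge2$. There exist a metric $g$ and a real $1$-form $A$ on $M$ such that
$$
\lambda_N(\Delta_g)<\cL_3(\Delta_g)\qquad\text{and}\qquad\lambda_N\big((d+iA)^*(d+iA)\big)<\lambda_2(\Delta_g).
$$
\end{prop}

\begin{proof}
By a theorem of Colin de Verdi\`ere \cite{CV}, there is a metric for which the eigenspace $\mathcal V$ of $\lambda_2(\Delta_g)$ has dimension $2N$. The first inequality then follows from Lemma \ref{courant}.

For a real $1$-form $A$, consider on $\mathcal V$ the alternating form
$$
\Omega_A(\phi,\psi)=\int_M\langle A,\phi\,d\psi-\psi\,d\phi\rangle\,dv_g .
$$
Choose $A$ so that $\Omega_A$ has maximal rank, and let $\mathcal Z$ be its kernel. Every form $\Omega_{A'}$ vanishes on $\mathcal Z\times\mathcal Z$, since otherwise $\Omega_{A+sA'}$ would have a larger rank for small $s$. So $\phi\,d\psi=\psi\,d\phi$ for all $\phi,\psi\in\mathcal Z$, and unique continuation gives $\dim\mathcal Z\le1$. As $\mathcal V$ has even dimension, $\Omega_A$ is nondegenerate, and the Hermitian form $i\Omega_A$ has $N$ eigenvalues of each sign.

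These are the derivatives at $s=0$ of the eigenvalues of $(d+isA)^*(d+isA)$ issuing from $\lambda_2(\Delta_g)$. The second inequality therefore holds for the form $sA$, with $s>0$ small.
\end{proof}

\end{document}
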